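\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}

\newcommand{\T}{\mathbb T^2}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ka}{\kappa}
\newcommand{\na}{\nabla}
\newcommand{\vt}{\vartheta}
\newcommand{\cD}{\mathcal D}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title[Steady states of the SQG equations]{Finite-energy steady states of the dissipative surface quasi-geostrophic equations: the exponent $3$ is sharp}
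\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the unforced surface quasi-geostrophic equation on the torus, with critical or supercritical dissipation, has a nonzero stationary weak solution in $L^p$ if and only if $p<3$. We also prove that smooth steady states of the inviscid equation are dense in $\dot H^{-s}$ if and only if $s>\frac12$.
\end{abstract}
\maketitle

\section{Introduction}

We study time-independent solutions of the surface quasi-geostrophic equations on $\T=\R^2/\Z^2$:
\begin{equation}\label{sqg}
\begin{cases}
u\cdot\na\theta+\nu\La^\gamma\theta=f,\\
u=u[\theta]:=\na^\perp\La^{-1}\theta .
\end{cases}\tag{SQG}
\end{equation}
Here $\nu\ge0$, $\La=(-\Delta)^{1/2}$, $\na^\perp=(-\partial_2,\partial_1)$, and $\La^{-1}$ annihilates constants. The force $f$ is smooth with zero mean, and the main case is $f=0$.

\begin{defn}
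A mean-zero $\theta\in L^2(\T)$ is a stationary weak solution of \eqref{sqg} if
\[
\int_{\T}\bigl(-\theta\,u[\theta]\cdot\na\phi+\nu\,\theta\La^\gamma\phi-f\phi\bigr)\,dx=0\qquad\text{for all }\phi\in C^\infty(\T).
\]
\end{defn}

The product $\theta u$ is integrable here, so no commutator formulation is needed.

\begin{thm}\label{thm}
Let $\nu\ge0$ and $0<\gamma\le\frac{101}{100}$.
\begin{enumerate}
\item[(a)] For every smooth mean-zero $f$ and every $s>\frac12$, the stationary weak solutions of \eqref{sqg} satisfying
\[
\theta\in W^{\frac{3-p}{300},\,p}(\T)\ \text{ for all }2\le p<3,\qquad \La^{-1}\theta\in C^{\frac9{10}}(\T)
\]
are dense in $\dot H^{-s}(\T)$. In particular there are infinitely many of them.
\item[(b)] If $\nu>0$ and $f=0$, the only stationary weak solution in $L^3(\T)$ is $\theta=0$.
\end{enumerate}
\end{thm}

Part (b) is the steady form of the conservation law of Isett and Vicol \cite{IV}. The new statement is (a), which shows that the exponent $3$ is optimal, even with the critical dissipation $\gamma=1$.

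\begin{rem}
For $\nu>0$ and $f=0$, nonzero stationary solutions were first constructed by Cheng, Kwon and Li \cite{CKL}. They allow $\gamma<\frac32$ and obtain $\La^{-1}\theta\in C^\alpha$ for $\alpha<\min(\frac23,2-\gamma)$, so that $\theta$ is controlled only as a distribution. Gismondi and Radu \cite{GR} obtained $\theta\in L^p$ with $p<\frac43$ for all $\gamma\le2$. Their solutions lie below $\dot H^{-1/2}$ and solve the equation in a paraproduct sense. For forced stationary solutions see \cite{DP}. We know of no earlier unforced dissipative example in $L^p$ for any $p\ge\frac43$.
\end{rem}

\begin{rem}
For the evolution problem, convex integration was introduced by Buckmaster, Shkoller and Vicol \cite{BSV}; see also \cite{IM}. Inviscid solutions in $C^{0-}$ that do not conserve $\|\La^{-1/2}\theta\|_2$ are due to Dai, Giri and Radu \cite{DGR} and to Isett and Looi \cite{IL}. In Lebesgue spaces, Bru\`e, Jin and Nguyen \cite{BJN} reached $p=\frac43+10^{-5}$ and asked about the whole range $p<3$. Theorem \ref{thm} settles the stationary counterpart of that question. When $\nu>0$ and $f=0$, each of our nonzero solutions is also an $L^2$ datum with two weak evolutions in $L^\infty_tL^2_x$: the constant one, and the decaying one of Resnick \cite{Res}. The constant one violates the energy inequality.
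\end{rem}

\begin{rem}
The numbers $\frac{101}{100}$, $\frac1{300}$ and $\frac9{10}$ are not optimized. Our range of $\gamma$ contains the supercritical and critical cases, but it is smaller than the range in \cite{CKL}. We prove no existence result for larger $\gamma$.
\end{rem}

We describe the method. At each step of an iteration the error is the divergence of a flux. We move this flux to a grid of thin strips with area fraction $M^{-3}$, and carry it there by a velocity $M$ times larger than the current one. The relative cost in $\int|\theta|^p$ is $M^{p-3}$. The difficulty is the odd multiplier obstruction. If a scalar $\vt$ generates the velocity and a scalar $\tau$ is carried by it, then
\[
\int\tau\,u[\vt]\,dx=-\int\vt\,u[\tau]\,dx ,
\]
so the two fluxes cancel. Moreover, $\vt$ is swept by the background flow, and there is no time variable to absorb this.

We remove both difficulties by making $\vt$ behave like a rigid body. We replace it by a lattice of tiny smooth vortices, each of which acts from outside as a radial multipole of high order. The forces between neighboring vortices can then be prescribed one at a time, like tensions in a bar framework. Such a lattice stays at rest under any force that is the divergence of a symmetric tensor (Proposition \ref{lattice}).

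Several ideas come from earlier work. We use a frequency-localized iteration as in \cite{CKL}, with the error in double divergence form as in \cite{BSV,IM}. Intermittent convex integration is due to Buckmaster and Vicol \cite{BV}. Its use near an $L^3$ threshold, with space-dependent bounds, appears in \cite{NV}, and our weights follow the $\beta$-model \cite{FSN}. Pairing a density and a velocity on thin strips comes from \cite{MS}. Exact vortices serve as building blocks in \cite{BCK,BJN}. For desingularization of vortex equilibria see \cite{ADPMW,HW}, and for perturbation of the level sets of radial and nested profiles see \cite{CCG,GPS}.

The lattice also gives a result on smooth solutions.

\begin{thm}[Density of smooth steady states]\label{thm2}
Let $\nu=0$ and $f=0$. For every $s>\frac12$, the mean-zero $C^\infty$ solutions of \eqref{sqg} are dense in $\dot H^{-s}(\T)$.
\end{thm}

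This fails for $s\le\frac12$, since the nonlinearity is continuous from $\dot H^{-1/2}$ to distributions \cite{CKL}. In \cite{CKL} it is also shown that weak limits of solutions in $L^2_t\dot H^{r}$, $r>-\frac12$, are solutions. By Theorem \ref{thm2}, the exponent $-\frac12$ cannot be lowered there, even for smooth steady states. Compare \cite{IM}, where smooth fields are approximated by rough time-dependent solutions, and \cite{CFG}, where smooth nonradial steady states are constructed on $\R^2$. Theorem \ref{thm2} is proved in Appendix \ref{appA}.

\subsection*{Notations}
We write $v^\perp=(-v_2,v_1)$, and $G(x)=\frac1{2\pi|x|}$ is the kernel of $\La^{-1}$ on $\R^2$. Functions on $\T$ are identified with periodic functions. The polynomials of degree at most $N$ form the space $\cP_N$. The operator $P_{\le\mu}$ has symbol $\phi_0(\xi/\mu)$, where $\phi_0$ is smooth and radial, equals $1$ for $|\xi|\le\frac12$, and vanishes for $|\xi|\ge1$. For a positive function $\omega$,
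\[
g=O_t(\omega)\quad\text{means}\quad|\na^jg(x)|\le C_j\,t^{-j}\omega(x)\ \text{ for all $x$ and all }j\ge0 .
\]
A compactly supported vector field or vector distribution $g$ is \emph{balanced} if its force $\int g$ and its torque $\int x^\perp\cdot g$ vanish. For a radial kernel $K$,
\begin{equation}\label{newton}
g_1\na K*g_2+g_2\na K*g_1\quad\text{is balanced.}
\end{equation}
All tensors are symmetric $2\times2$ matrix fields. We set
\[
\cD R=\dv\bigl((\dv R)^\perp\bigr)=\partial_1\partial_2(R_{11}-R_{22})+(\partial_2^2-\partial_1^2)R_{12}.
\]
Define $\cB F$ by $(\cB F)_{11}=-(\cB F)_{22}=2\partial_1\partial_2\Delta^{-2}F$ and $(\cB F)_{12}=(\partial_2^2-\partial_1^2)\Delta^{-2}F$. Then $\cD\cB F=F$ for mean-zero $F$, and $\cB$ is bounded on $L^\infty(\T)$. This is a version of the algebraic lemma of \cite{CKL}.

\section{Proof of Theorem \ref{thm}}

For an integer $m\ge1000$ and a power of two $\la$, put
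\[
S_{m,\la}(A)=\la^{-1-25/m^2}A^2\min\bigl(1,\la^{-1/96}A\bigr)^{40}.
\]
We call $(\theta,R,A)$ \emph{$(m,\la)$-admissible} if the following hold.
\begin{itemize}
\item The mean-zero scalar $\theta$ and the tensor $R$ have frequencies in $\{|\xi|\le\la\}$, and
\begin{equation}\label{relaxed}
u[\theta]\cdot\na\theta+\nu\La^\gamma\theta=P_{\le\la/4}f+\cD R .
\end{equation}
\item The weight $A$ maps $\T$ to $[1,\la]$, and $\log A$ is $\la$-Lipschitz.
\item $|\theta|+|u[\theta]|\le A$ and $|R|\le S_{m,\la}(A)$ pointwise.
\end{itemize}
Suppose that $\la\ge\La_0(m)$, a threshold that also depends on $\nu,\gamma,f$. From such a triple, Proposition \ref{step} produces an $(m,\la_+)$-admissible triple $(\theta_+,R_+,A_+)$, with $2\la\le\la_+\le\la^{1+1/m}$, such that
\begin{gather}
\|A_+\|_3\le(\la_+/\la)^{\frac1m}\|A\|_3,\qquad
\|A_+\|_\infty\le(\la_+/\la)^{\frac1{12}+\frac1m}\|A\|_\infty,\label{it1}\\
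|\theta_+-\theta|\le A_+\mathbf 1_{\{A_+\ge\la_+^{1/96}\}}+\la^{-5},\qquad
\|P_{\le\la}(\theta_+-\theta)\|_\infty\le\la^{-5}.\label{it2}
\end{gather}

\begin{proof}[Proof of Theorem \ref{thm}]
(a) Fix a mean-zero trigonometric polynomial $\theta_0$, and $m_0\ge1000$ with $3/m_0<s-\frac12$. Define $R_0$ from \eqref{relaxed} by means of $\cB$. It is bounded independently of $\la_0$. Take the constant weight $A_0=\la_0^{1/2+13/m_0^2}$. Since $S_{m_0,\la_0}(A_0)=\la_0^{1/m_0^2}$, the triple is $(m_0,\la_0)$-admissible for large $\la_0$.

Apply Proposition \ref{step} repeatedly. Admissibility persists when $m$ increases. We may therefore put $m_{n+1}=m_n+1$ if $\la_{n+1}\ge\La_0(m_n+1)$, and $m_{n+1}=m_n$ otherwise. Then $m_n\to\infty$ and $\la_{n+1}=\la_n^{1+o(1)}$. By \eqref{it1},
\[
\|A_n\|_3\le\la_n^{o(1)},\qquad\|A_n\|_\infty\le\la_n^{\frac1{12}+o(1)},\qquad\|A_{n+1}\|_3\le A_0\la_{n+1}^{1/m_0}\le\la_n^{\frac12+\frac3{m_0}} .
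\]
For $2\le p<3$, \eqref{it2} gives
\[
\|\theta_{n+1}-\theta_n\|_p\le\la_{n+1}^{-\frac{3-p}{96p}}\|A_{n+1}\|_3^{3/p}+\la_n^{-5},\qquad
\|\La^{-1}(\theta_{n+1}-\theta_n)\|_{C^{9/10}}\lesssim\la_n^{-\frac1{10}}\|A_{n+1}\|_\infty .
\]
Since $96p<300$, Bernstein's inequality shows that $\theta_n$ converges to some $\theta$ in all the stated spaces. Also $\|R_n\|_1\le\la_n^{-1}\|A_n\|_3^2\to0$. Convergence in $L^2$ allows us to pass to the limit in \eqref{relaxed}, so $\theta$ is a stationary weak solution. Finally, \eqref{it2} yields
\[
\|\theta-\theta_0\|_{\dot H^{-s}}\lesssim\sum_{n\ge0}\bigl(\la_n^{\frac12+\frac3{m_0}-s}+\la_n^{-5}\bigr),
\]
which tends to $0$ as $\la_0\to\infty$.

(b) Test with $\phi=P_{\le\mu}^2\La^{-1}\theta$. Since $\theta u\in L^{3/2}$ and $\na\phi\to\na\La^{-1}\theta$ in $L^3$ as $\mu\to\infty$,
\[
\nu\|\La^{\frac{\gamma-1}2}P_{\le\mu}\theta\|_2^2\longrightarrow\int\theta\,\na^\perp\La^{-1}\theta\cdot\na\La^{-1}\theta\,dx=0 .
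\]
Hence $\theta=0$.
\end{proof}

\subsection*{Parameters}
Let $\ka$ be the largest power of two not exceeding $\la^{1/m^3}$, and set
\begin{equation}\label{par}
M=\ka^m,\quad\ell=\la^{-1},\quad h=M^{-24}\ell,\quad D=M^3h,\quad d=\ka^{-2}h,\quad\la_+=\ka^3h^{-1}.
\end{equation}
Thus $D$ is the spacing of the grid, $h$ is the width of its strips, and $d$ is the spacing of the vortices.

We also fix a large integer $N=N(m)$. A quantity is \emph{negligible} if it is uniformly $O(h^{-C}\ka^{-N})$ with an absolute exponent $C$, and $\approx$ denotes equality up to a negligible term. We take $N$ so large that all negligible terms below are at most $\la^{-10}$ for large $\la$. Implicit constants may depend on $m,N,\nu,\gamma,f$, but not on $\la$ or on the triple.

We use the following fact repeatedly. Let $k_t=t^{-2}k(\cdot/t)$, where all moments of $|k|$ are finite. The mass of $|k_t|$ outside the disc of radius $\ka t/10$ is $O(\ka^{-j})$ for every $j$. Consequently, if $\la^{-C}\le\omega\le\la^C$ and $\omega$ varies by a bounded factor on discs of radius $\ka t$, then
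\begin{equation}\label{conv}
|k_t|*\omega\lesssim\omega .
\end{equation}
The operators $t^j\na^jP_{\le1/t}$ and $t^{r-2}\cB\La^r(1-P_{\le1/t})$, $0\le r<2$, have kernels of this type.

\section{Construction of $\theta_+$}\label{sec3}

Let $(\theta,R,A)$ be $(m,\la)$-admissible. Define
\[
a(x)=\sup_yA(y)e^{-|x-y|/(\ka\ell)},\qquad S=S_{m,\la}(a).
\]
Then $A\le a\le\|A\|_\infty$, $\log a$ is $(\ka\ell)^{-1}$-Lipschitz, and $\la^{-2}\le S\lesssim M^{-1}ha^2$. Since $A^3$ is comparable to its averages on discs of radius $\ell$, we have $a(x)^3\lesssim\ell^{-2}\int A(y)^3e^{-3|x-y|/(\ka\ell)}dy$. This and \eqref{conv} give
\begin{equation}\label{basic}
\int_{\T}a^3\lesssim\ka^2\int_{\T}A^3,\qquad\theta,\ u[\theta]=O_\ell(a),\qquad R=O_\ell(S).
\end{equation}

\subsection{The leading order part}
Put $n_1=(1,0)$, $n_2=(0,1)$ and $n_3=(1,1)$. The points $z\in D\Z^2$ are the \emph{nodes}. An \emph{edge} joins two adjacent nodes in direction $n_1$ or $n_2$. Let $\cG$ be the union of the lines through the nodes in all three directions.

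Fix a nonzero even $\beta\in C_c^\infty(-1,1)$ orthogonal to $\cP_N$. Its Hilbert transform $H\beta$ is odd. On $(1,\infty)$ it is analytic, decaying and not identically zero, so it is not a polynomial on $(10,11)$. Hence there is an odd $\alpha\in C_c^\infty(\{10<|y|<11\})$ orthogonal to $\cP_N$ with $\int\alpha H\beta=1$.

Choose even functions $\chi_0,\chi_1=O_h(1)$ on $\R$ such that
\begin{itemize}
\item $\chi_0(x_1)=1$ for $|x_1|\le\frac D2-2\ka h$, and $\chi_0(x_1)=0$ for $|x_1|\ge\frac D2-\ka h$;
\item $\chi_1(x_1)=1$ for $|x_1|\le\frac D2-4\ka h$, $\chi_1(x_1)=0$ for $|x_1|\ge\frac D2-3\ka h$, and $\int\chi_1=D$.
\end{itemize}
(The function $\chi_1$ exceeds $1$ near the ends.) For a horizontal edge $e$, in coordinates centered at its midpoint, set
\[
\vt_e=\chi_0(x_1)\beta(x_2/h),\qquad\tau_e=\chi_1(x_1)\alpha(x_2/h),\qquad Y_e=M^3\chi_1(x_1)(\alpha H\beta)(x_2/h)\,n_1 .
\]
These are supported in $\square_e=\{|x_1|\le\frac D2-\ka h,\ |x_2|\le11h\}$. For vertical edges we rotate by a right angle. Distinct rectangles $\square_e$ are at distance at least $\ka h/2$, and $\dist(\supp\tau_e,\cG)\ge10h$. If $e$ has direction $n_k$, then
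\begin{equation}\label{Y}
Y_e=O_h(M^3),\qquad Y_e\text{ is even about the midpoint of }e,\qquad\int Y_e=D^2n_k .
\end{equation}

\begin{lemm}\label{strip}
For $g=\vt_e$ or $g=\tau_e$ we have
\begin{equation}\label{decay}
G*g=O_h\bigl(h(1+h^{-1}\dist(\cdot,\square_e))^{-N}\bigr),\qquad P_{\le1/(\ka h)}g\approx0 .
\end{equation}
Moreover $M^3\tau_e\na^\perp G*\vt_e\approx Y_e$, and the same holds for first derivatives.
\end{lemm}

\begin{proof}
Take $e$ horizontal. The moment conditions give $g=(h\partial_2)^{N+1}\tilde g$, where $\tilde g=O_h(1)$ is supported in $\square_e$. Cut $G$ smoothly at radius $h$ and move the derivatives to its outer part. This proves the first bound. Moving them to the kernel of $P_{\le1/(\ka h)}$ proves the second. By the same argument, $(1-\chi_0(x_1))\beta(x_2/h)$ induces a negligible velocity on $\supp\tau_e$, with negligible gradient. The velocity induced by $\beta(x_2/h)$ is $(H\beta)(x_2/h)n_1$.
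\end{proof}

By \eqref{decay}, $\La^{-1}$ of a periodic sum of these functions is the corresponding sum of the $G*g$.

\subsection{Matching}
The next lemma moves the error to the grid.

\begin{lemm}\label{conc}
Let $Q=O_\ell(S)$ be a tensor on $\T$. There are numbers $J_e$ and smooth tensors such that
\[
\cD Q=\cD(Q^{\rm grid}+Q^{\rm node}+Q^{\rm off}),\qquad(\dv Q^{\rm grid})^\perp=\sum_eJ_eY_e ,
\]
and the following hold.
\begin{itemize}
\item $|J_e|\lesssim S/\ell$ on $e$, and $J_e=0$ unless $e$ lies within $3D$ of $\supp Q$.
\item $Q^{\rm grid}=O_h(M^3S)$ is supported within $11h$ of $\cG$ and within $3D$ of $\supp Q$.
\item $|Q^{\rm node}|\lesssim\ka^2M^{-21}S$, with support within $5\ka h$ of the nodes.
\item $|Q^{\rm off}|\lesssim M^{-36}S$.
\end{itemize}
\end{lemm}

\begin{proof}
Write $Q=\sum_{k=1}^3Q_k\,n_k\otimes n_k$. Let $\zeta_h$ be an even mollifier supported in the disc of radius $h$, and put
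\[
\Sigma_k(x)=\frac{D^2}2\,n_k\otimes n_k\int_{-1}^1\zeta_h(x-tDn_k)\,dt,\qquad
J(x)=\sum_{k=1}^3n_k^\perp\,\frac{Q_k(x+Dn_k)-Q_k(x-Dn_k)}{2D}.
\]
Then $\Sigma_k=O_h(M^3)$ is even and has integral $D^2n_k\otimes n_k$, and $J=(J_1,J_2)=O_\ell(S/\ell)$. Since $\dv\Sigma_k=\frac D2n_k(\zeta_h(x+Dn_k)-\zeta_h(x-Dn_k))$,
\[
\Bigl(\dv\sum_z\sum_{k=1}^3Q_k(z)\Sigma_k(x-z)\Bigr)^\perp=D^2\sum_zJ(z)\zeta_h(x-z).
\]

\noindent\texttt{The grid part.} For an edge $e=[z,z']$ of direction $n_k$, let $J_e=\frac12(J_k(z)+J_k(z'))$. Let $e^\pm$ be the two edges of direction $n_k$ at the origin. By \eqref{Y}, the field $\frac12(Y_{e^+}+Y_{e^-})-D^2n_k\zeta_h=O_h(M^6)$ is even and has zero integral. Lemma \ref{beam} writes it as $(\dv B_k)^\perp$, where $B_k=O_h(M^{12}h)$ is odd and supported in a $2D\times22h$ rectangle along $e^+\cup e^-$. Set
\begin{equation}\label{grid}
Q^{\rm grid}=\sum_z\sum_{k=1}^3Q_k(z)\Sigma_k(x-z)+\sum_z\sum_{k=1}^2J_k(z)B_k(x-z).
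\end{equation}
This tensor has the required divergence. The second sum is $O_h(M^{-12}S)$, so the size is also as claimed.

\smallskip
\noindent\texttt{The node part.} For $k=1$ let
\[
W_1=\bigl(Y_{e^+}+Y_{e^-}-M^3(\alpha H\beta)(x_2/h)n_1\bigr)\mathbf 1_{\{|x_1|\le D/2\}},
\]
and define $W_2$ by rotation. The field $W_1$ is smooth, even, and supported in $\{|x_1|\le4\ka h,\ |x_2|\le11h\}$. Its integral vanishes because $\int\chi_1=D$. By Lemma \ref{beam}, $W_k=(\dv E_k)^\perp$ with $E_k=O_h(\ka^2M^3h)$ odd. Put $Q^{\rm node}=-\sum_{z,k}J_k(z)E_k(x-z)$. It obeys the stated bound.

\smallskip
\noindent\texttt{The remainder.} Let $X=Q-Q^{\rm grid}-Q^{\rm node}$ and $P=P_{\le1/D}$, and define
\[
Q^{\rm off}=PX+\cB(1-P)\cD X .
\]
Then $\cD Q^{\rm off}=\cD X$. The function $\dv Y_e$ is supported near the endpoints of $e$. Near a node $z$, the function $\cD(Q^{\rm grid}+Q^{\rm node})$ is the sum of $(J_e-J_k(z))\dv Y_e$ over the four edges at $z$. Since $|J_e-J_k(z)|\lesssim DS\ell^{-2}$, we get $|\cD X|\lesssim M^6S\ell^{-2}$. By \eqref{conv},
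\[
|\cB(1-P)\cD X|\lesssim M^6D^2\ell^{-2}S=M^{-36}S .
\]

To bound $PX$, let $b$ be any of $\Sigma_k,B_k,E_k$. Then $|Pb(x)|\lesssim\|b\|_1D^{-2}(1+|x|/D)^{-j}$ for all $j$. Poisson summation gives $D^2\sum_zq(z)Pb(x-z)=(q*b)(x)$ for every affine $q$. Expand $Q_k$ to first order at $x$. Since $\Sigma_k$ is even, the image under $P$ of the first sum in \eqref{grid} is $Q+O(D^2\ell^{-2}S)$. The same is true of $PQ$. For $b=B_k$ or $E_k$ we have $\int b=0$ and $\|b\|_1\lesssim M^{12}h^2D$. Subtracting $J_k(x)$ from $J_k(z)$ gives
\[
\Bigl|\sum_zJ_k(z)Pb(x-z)\Bigr|\lesssim\|b\|_1D^{-1}\ell^{-2}S\lesssim M^{-36}S .\qedhere
\]
\end{proof}

We add a perturbation only where $a$ is large enough to dominate the dissipation. Let
\[
T=M^{-3/4}\la^{1/96}.
\]
The sets $\{a\le T\}$ and $\{a\ge2T\}$ are at distance at least $\ka\ell\log2$. Choose $\chi=O_\ell(1)$ equal to $0$ on the first and $1$ on the second. Apply Lemma \ref{conc} to $R_1=\chi R$ and to $R_2=(1-\chi)R$. From now on, $J_e$ denotes the numbers belonging to $R_1$. With $x_e$ the midpoint of $e$, define
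\begin{equation}\label{amp}
\vt=\sum_{J_e\ne0}a_e\vt_e,\qquad\tau=\sum_{J_e\ne0}c_e\tau_e,\qquad a_e=Ma(x_e),\qquad c_e=-M^3J_e/a_e .
\end{equation}
Then $|c_e|\lesssim M^{-23}a(x_e)$. Let $\Psi=\La^{-1}(\theta+\tau+\vt)$. By \eqref{basic} and \eqref{decay}, both $\vt$ and $\na\Psi$ are $O_h(Ma)$.

\begin{lemm}[Equilibrium]\label{equil}
There is a tensor $\sigma=O_h(\ka M^2ha^2)$, supported within $h$ of $\cG$ and within $3D$ of $\{a\ge T\}$, such that $\vt\na\Psi\approx\dv\sigma$.
\end{lemm}

\begin{proof}
By \eqref{decay}, different edges interact negligibly. With $Z_e=M^3\vt_e\na G*\tau_e$ we obtain
\[
\vt\na\Psi\approx\sum a_e\vt_e\na\La^{-1}\theta+\sum a_e^2\,\vt_e\na G*\vt_e-\sum J_eZ_e .
\]
We treat the first two sums edge by edge, taking $e$ horizontal.

In the first, replace $\na\La^{-1}\theta$ by its Taylor polynomial in $x_2$ of degree $N-1$. The error is negligible. The resulting field $g$ satisfies $\int g\,dx_2=\int x_2g\,dx_2=0$. By Lemma \ref{beam} it is the divergence of a tensor $O_h(Mha^2)$.

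In the second, $g=\vt_e\na G*\vt_e$ is balanced by \eqref{newton}. Since $g_1$ is even and $g_2$ is odd in $x_2$, we have $\int g_2\,dx_2=\int x_2g_1\,dx_2=0$. The function $\partial_1\vt_e$ is supported within $3\ka h$ of the endpoints, and $G*\partial_1\vt_e$ decays away from that set as in \eqref{decay}. Hence $\|g_1\|_1\lesssim\ka h^2$. Lemma \ref{beam} gives a contribution $O_h(\ka ha_e^2)$.

For the third sum, $Z_e=O_h(M^3)$ is even about $x_e$. By \eqref{newton} and Lemma \ref{strip},
\[
-\int Z_e^\perp=M^3\int\tau_e\na^\perp G*\vt_e\approx D^2n_k .
\]
After adding $\zeta_h(x-x_e)$ times a negligible vector, the fields $-Z_e^\perp$ satisfy \eqref{Y}. These are the only properties of $Y_e$ used to construct \eqref{grid}, and the rectangles now have width $2h$. That construction therefore gives $-\sum J_eZ_e\approx\dv\sigma'$ with $\sigma'=O_h(M^3S)=O_h(M^2ha^2)$.
\end{proof}

\subsection{Replacement by a vortex lattice}
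The next proposition is the main tool. It is proved in Appendix \ref{appA}, independently of \eqref{par}.

\begin{prop}\label{lattice}
Fix $\eta>0$ and a sufficiently large $N$. Let $h^{-1}$ and $\ka$ be large powers of two with $h^{-\eta}\le\ka\le h^{-1}$, and let $d=\ka^{-2}h$. Let $b:\T\to[1,h^{-2}]$ be such that $\log b$ is $h^{-1}$-Lipschitz. Suppose that smooth scalars $\vt,\psi$ and a tensor $\sigma$ satisfy, with $\Psi=\psi+\La^{-1}\vt$,
\[
\vt,\ \na\Psi=O_h(b),\qquad\sigma=O_h(hb^2),\qquad\vt\na\Psi\approx\dv\sigma .
\]
Then there are a scalar $\theta^\sharp=O_d(\ka^{10}b)$ and a vector field $v^\sharp=O_d(\ka^{11}b)$, both supported within $h$ of $\supp\vt\cup\supp\sigma$, such that
\begin{equation}\label{lat}
\bigl(\na^\perp\psi+u[\theta^\sharp]\bigr)\cdot\na\theta^\sharp\approx0,\qquad u[\theta^\sharp]\approx u[\vt]+v^\sharp,\qquad P_{\le1/h}(\theta^\sharp-\vt)\approx0 .
\end{equation}
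The constants, and the required smallness of $h$, depend only on $\eta$, $N$ and the constants in the hypotheses.
\end{prop}

We apply it with $\psi=\La^{-1}(\theta+\tau)$, $b=\ka Ma$ and the tensor of Lemma \ref{equil}, and define
\begin{equation}\label{new}
w=\theta^\sharp+\tau,\qquad\theta_+=\theta+P_{\le\la_+/4}w-\int_{\T}w .
\end{equation}
Both $\theta^\sharp$ and $v^\sharp$ are supported within $2h$ of $\cG$, so they vanish near $\supp\tau$.

\section{Error estimates for $R_+$}

\begin{prop}\label{step}
Let $\nu,\gamma,f$ be as in Theorem \ref{thm}. For each $m\ge1000$ there is $\La_0(m)$ with the following property. If $\la\ge\La_0(m)$ and $(\theta,R,A)$ is $(m,\la)$-admissible, then $\theta_+$ in \eqref{new} belongs to an $(m,\la_+)$-admissible triple satisfying \eqref{it1} and \eqref{it2}.
\end{prop}

\begin{proof}
\texttt{The new weight.} Set
\[
A_+=\ka^{20}a\,\omega,\qquad\omega(x)=1+Me^{-\dist(x,\cG)/(\ka^2h)}+M^2e^{-\dist(x,D\Z^2)/(\ka^2h)} .
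\]
Then $1\le A_+\le\la_+$, and $\log A_+$ is $2(\ka^2h)^{-1}$-Lipschitz. The average of $\omega^3$ over a cell of side $D$ is
\[
\lesssim1+M^3\frac{\ka^2h}D+M^6\Bigl(\frac{\ka^2h}D\Bigr)^2\lesssim\ka^4 .
\]
Since $a$ varies by a bounded factor on each cell, \eqref{basic} gives $\|A_+\|_3\le\ka^{23}\|A\|_3$. Also $\|A_+\|_\infty\le\ka^{23}M^2\|A\|_\infty$. As $\la_+/\la=\ka^{24m+3}$, this proves \eqref{it1}.

\medskip
\noindent\texttt{The perturbation.} Let
\[
\Omega=\{x:\ \dist(x,\cG)\le\ka^2h,\ a(x)\ge T/2\},\qquad\mu=(\ka h)^{-1}.
\]
By \eqref{decay} and Proposition \ref{lattice},
\begin{equation}\label{w}
|w|+|u[w]|\lesssim\ka^{12}Ma,\qquad P_{\le\mu}w\approx0 .
\end{equation}
Moreover, $w$ and $u[w]$ are negligible at all points within $\ka^2h/2$ of the complement of $\Omega$. Since $w=O_d(\la^2)$ and $d\la_+=\ka$, the difference $\theta_+-\theta-w$ is negligible in $C^2$. On $\Omega$ we have $A_+\gtrsim\ka^{20}Ma$, and hence $A_+\ge\la_+^{1/96}$. This proves \eqref{it2} and the bound $|\theta_+|+|u[\theta_+]|\le A_+$.

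\medskip
Let $F_+=u[\theta_+]\cdot\na\theta_++\nu\La^\gamma\theta_+-P_{\le\la_+/4}f$. By \eqref{lat}, the term $u[\theta+w]\cdot\na\theta^\sharp$ is negligible. So is the change in the truncation of $f$. Therefore
\[
F_+\approx\underbrace{\cD R+u[w]\cdot\na\tau}_{\text{Mismatch error}}
+\underbrace{u[\theta]\cdot\na\tau+u[w]\cdot\na\theta}_{\text{Transport error}}
+\underbrace{\nu\La^\gamma w}_{\text{Dissipation error}} .
\]

\noindent\texttt{Mismatch error.} Since $v^\sharp=0$ near $\supp\tau$, Lemma \ref{strip} and \eqref{amp} give
\[
u[w]\cdot\na\tau\approx\dv\bigl(\tau\,u[\vt+\tau]\bigr)\approx-\dv\sum J_eY_e+\dv\sum c_e^2\,\tau_e\na^\perp G*\tau_e .
\]
The first term is $-\cD R_1^{\rm grid}$. By \eqref{newton} and Lemma \ref{beam}, the second is $\cD R_M$, where $R_M$ is supported in $\Omega$ and $|R_M|\lesssim M^6h\cdot M^{-46}a^2$. Up to a negligible term, the mismatch error is thus
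\[
\cD\Bigl(R_2^{\rm grid}+R_M+\sum_{i=1}^2(R_i^{\rm node}+R_i^{\rm off})\Bigr).
\]

\noindent\texttt{Transport error.} Call this term $F_T$. Since $|\na\tau|\lesssim M^{-23}a/h=Ma/\ell$, we have $|F_T|\lesssim\ka^{12}Ma^2/\ell$. The frequencies of $\theta$ are at most $\la\le\mu/4$. Hence \eqref{decay} and \eqref{w} imply $P_{\le\mu/4}F_T\approx0$. Put $R_T=\cB(1-P_{\le\mu/4})F_T$. By \eqref{conv},
\[
|R_T|\lesssim\ka^{14}h^2Ma^2/\ell=\ka^{14}M^{-23}ha^2 ,
\]
and $R_T$ is negligible outside $\Omega$ by the decay of the kernel.

\medskip
\noindent\texttt{Dissipation error.} Put $R_D=\nu\cB\La^\gamma(1-P_{\le\mu/4})w$. Then $\cD R_D\approx\nu\La^\gamma w$, and $R_D$ is negligible outside $\Omega$. Since $M^{25}\le\la^{1/96-1/100}$ and $\gamma\le\frac{101}{100}$, we have $M^{24}h^{1-\gamma}\le T$. On $\Omega$ it follows that
\[
|R_D|\lesssim\ka^{14}h^{2-\gamma}Ma\lesssim\ka^{14}M^{-23}ha^2 .
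\]

Let $\tilde R$ be the sum of all these tensors. Then $F_+=\cD\tilde R+E$, where $E$ is negligible and has zero mean. The frequencies of $F_+$ are at most $\la_+/2$. Thus $R_+=P_{\le\la_+}(\tilde R+\cB E)$ solves \eqref{relaxed} at the new step. The comparison in Appendix \ref{appC} shows that $|\tilde R+\cB E|\lesssim\ka^{-1}S_{m,\la_+}(A_+)$. By \eqref{conv}, $R_+$ obeys the same bound. Hence $|R_+|\le S_{m,\la_+}(A_+)$ for large $\la$.
\end{proof}

\appendix

\section{The vortex lattice}\label{appA}

We use the following lemma on a single vortex. It is proved in Appendix \ref{appB}. Here $B_\rho$ is the disc of radius $\rho$ about the origin.

\begin{lemm}\label{vortex}
Let $J\in\mathbb N$ and $C_*\ge1$ be given, and let $\rho>0$ be sufficiently small. Consider polynomials $\Pi$ of degree at most $J$ with coefficients bounded by $C_*$, and $C_*$-Lipschitz functions $\varphi$ on $\overline B_\rho$ with $\varphi(0)=0$. There is a map $(\Pi,\varphi)\mapsto\Theta\in C_c(B_\rho)$, continuous in the uniform norms, with the following properties.
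\begin{enumerate}
\item[(i)] $|\langle\Theta-\Pi(\Delta)\delta_0,g\rangle|\le C\rho\|g\|_{C^{2J+2}(B_\rho)}$, where $C=C(J,C_*)$.
\item[(ii)] If $\varphi$ is smooth, then $\Theta$ is smooth and
\[
\na^\perp(G*\Theta+\varphi)\cdot\na\Theta=\Bigl(\int\Theta\na^\perp\varphi\Bigr)\cdot\na\Theta^*,\qquad\int\Theta\,x^\perp\cdot\na\varphi=0,
\]
for some $\Theta^*\in C_c^\infty(B_\rho)$. The $C^j$ norms of $\Theta$ and $\Theta^*$ are bounded in terms of $j,J,C_*,\rho$ and $\|\varphi\|_{C^{j+1}}$.
\end{enumerate}
\end{lemm}

Thus the vortex is exactly steady once the total force on it vanishes. Multiplying $\Pi,\varphi,\Theta$ by a common constant gives the same statement at any amplitude.

\begin{proof}[Proof of Proposition \ref{lattice}]
Take $d$ as the unit of length, dividing $\psi,\Psi,\sigma$ by $d$. The torus then has side $1/d$, and
\[
\vt,\ \na\Psi=O_{\ka^2}(b),\qquad\sigma=O_{\ka^2}(\ka^2b^2).
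\]
The weight $b$ varies by a factor at most $2$ over distances $O(\ka)$. Given $N\ge10$, we shall choose a large integer $k$, then $C_*$, then a small $\rho$, and finally require $\ka$ to be large. Constants $C$ may depend on $N$, and constants $C_k$ also on $k$. Neither depends on $\rho$ or $\ka$.

\medskip
\noindent\texttt{Step 1: the framework.} Fix a power of two $L>N+1$ and tile the torus by squares of side $L$, called \emph{blocks}. The \emph{sites} $x_i$ form a small $L\Z^2$-periodic perturbation of $(\Z+\frac12)^2$. A \emph{bond} is a pair of sites at distance less than $r_*=1.7$. Each site has eight bonds, and all other pairs are at distance more than $1.9$. We choose the perturbation so that:
\begin{itemize}
\item the eight bonds at each site have distinct lengths;
\item no nonzero element of $\cP_N$ vanishes at all sites of a block;
\item the bonds of one block, or of two blocks with a common side, form an infinitesimally rigid framework.
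\end{itemize}
The first property is generic. The other two are open conditions, and they hold for the square grid with its diagonals.

A \emph{load} is a sum $\sum F_i\delta_{x_i}$ with $F_i\in\R^2$, and its size is $\max|F_i|$. A tension $t$ in the bond $ij$ is the load $t\frac{x_j-x_i}{|x_j-x_i|}(\delta_{x_i}-\delta_{x_j})$. Rigidity means that only infinitesimal rigid motions of the sites are orthogonal to all tensions. By duality, each balanced load on one block, or on two adjacent blocks, is a sum of tensions.

Tile the torus also by closed squares of side $8\ka$, each a union of blocks. Select those that meet the $\ka$-neighborhood of $\supp\vt\cup\supp\sigma$. We keep exactly the blocks that intersect a selected square, with their sites and bonds.

Let $B,B'$ be kept blocks with $r=r(B,B'):=1+\dist(B,B')\le2\ka$. Selected squares touching $B$ and $B'$ must intersect. Hence $B$ and $B'$ are joined by a chain of at most $Cr$ kept blocks, consecutive ones sharing a side. (If the squares share only a corner, pass through that corner, which is within $Cr$ of both blocks.) Given a balanced load of size $F$ on $B\cup B'$, move the part on $B$ along the chain, preserving its force and torque at each step. Successive differences are balanced on adjacent blocks. This writes the load, linearly, as a sum of tensions at most $CrF$, in bonds within $Cr$ of $B$.

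A given bond is used by at most $Cn^3$ pairs of blocks with $n\le r<n+1$. Let $x_B$ be the lower left site of $B$, and put $b_i=b_B=\ka^{10}b(x_B)$ for $x_i\in B$. Since $\sum n^4n^{-6}<\infty$, we conclude:
\begin{equation}\label{resolve}
\parbox{0.82\linewidth}{a sum of balanced loads on pairs $B\cup B'$ with $r\le2\ka$, each of size at most $\varepsilon r^{-6}b_B^2$, equals a sum of tensions $|t_{ij}|\le C\varepsilon b_i^2$ that depend linearly on the loads.}
\end{equation}

\medskip
\noindent\texttt{Step 2: multipoles.} We have $-\partial_r\Delta^jG=g_jr^{-2j-2}$, where $g_0>0$ and $g_{j+1}=(2j+1)(2j+3)g_j$. For $k>N$ and polynomials $p_i$ of degree at most $7$ with coefficients $O(b_i)$, set
\[
\mu_i=\Pi_i(\Delta)\delta_{x_i},\qquad\Pi_i(t)=g_{2k}^{-1/2}r_*^{2k}\,t^kp_i\Bigl(\frac t{16k^2}\Bigr).
\]
Each $\mu_i$ annihilates $\cP_N$. Since $\Delta$ commutes with rotations, $\mu_i\na\varphi$ has no torque about $x_i$ for any smooth $\varphi$. For $n\le14$ we have $g_{2k+n}=g_{2k}(16k^2)^n(1+O(1/k))$. Hence, with $r_{ij}=|x_i-x_j|$, the forces $\int\mu_i\na G*\mu_j$ and $\int\mu_j\na G*\mu_i$ form a tension
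\begin{equation}\label{tension}
T_{ij}=r_{ij}^{-2}(r_*/r_{ij})^{4k}\bigl(p_i(r_{ij}^{-2})p_j(r_{ij}^{-2})+E_{ij}\bigr),\qquad|E_{ij}|\le Cb_ib_j/k .
\end{equation}

Orient each kept bond. To a bond $i\to j$ we attach a variable $y_{ij}\in[-b_j,b_j]$, and we prescribe
\[
p_i(r_{ij}^{-2})=b_i,\qquad p_j(r_{ij}^{-2})=y_{ij}.
\]
On bonds leading to discarded sites we prescribe the value $0$. The eight lengths at a site are distinct, so these conditions determine $p_i$, with coefficients at most $Cb_i$. Finally, put $\Gamma_i=L^2\vt(x_B)$ if $x_i=x_B$, and $\Gamma_i=0$ otherwise.

\medskip
\noindent\texttt{Step 3: potentials.} Fix $\zeta\in C_c^\infty([0,1))$, equal to $1$ near $0$, with $\int_0^1\zeta(r)r^jdr=0$ for $0\le j\le N$. Then $G_0=\zeta(|x|/\ka)G$ annihilates $\cP_N$. The periodic kernel of $\La^{-1}$ is even, smooth away from $0$, and differs from $G$ by a smooth function near $0$ \cite[Ch.~VII, Theorem 2.17]{SW}. It therefore equals $G_0+G_1$, where $G_1=O_\ka(1)$ is even.

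Our unknowns are the $y_{ij}$, numbers $s_i\in[-b_i,b_i]$, and $C_*b_i$-Lipschitz functions $\varphi_i$ on $x_i+\overline B_\rho$ that vanish at $x_i$. They range over a compact convex set $\mathcal K$. We shall define a continuous map $(y,s,\varphi)\mapsto(y',s',\varphi')$ of $\mathcal K$ into itself.

Let $\Theta_i$ be the vortex of Lemma \ref{vortex} at $x_i$, with $J=k+7$, amplitude $b_i$, polynomial $\Gamma_i+s_i+\Pi_i$ and potential $\varphi_i$. The error $\Theta_i-(\Gamma_i+s_i)\delta_{x_i}-\mu_i$ has norm at most $C_k\rho b_i$ as a functional on $C^{2J+2}$. By the second property in Step 1, we can choose $s_i'$ linearly in these errors so that
\[
\tilde\Theta_i:=\Theta_i+(s_i'-s_i)\delta_{x_i}=\Gamma_i\delta_{x_i}+\mu_i+e_i,\qquad\sum_{x_i\in B}e_i\ \text{ annihilates }\cP_N\text{ for each }B,
\]
and $|s_i'|+\|e_i\|\le C_k\rho b_i\le b_i$. Set $\tilde\theta=\sum\tilde\Theta_i$ and $\varpi_B=\sum_{x_i\in B}(\mu_i+e_i)$. Then
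\begin{equation}\label{weak}
\langle\tilde\theta-\vt,g\rangle\approx0\qquad\text{for every periodic }g=O_\ka(1).
\end{equation}
Indeed, $\langle\varpi_B,g\rangle\approx0$ by Taylor's formula. The $x_B$ lie on a translate of $L\Z^2$, so $\sum_BL^2(\vt g)(x_B)\approx\int\vt g$ by Poisson summation.

Define
\[
\Phi=\psi+G_1*\tilde\theta,\qquad\varphi_i'=\Phi+\sum_{j\ne i}G_0*\tilde\Theta_j+\text{const},\qquad\varphi_i'(x_i)=0 .
\]
We have $\Phi-\Psi=G_1*(\tilde\theta-\vt)-G_0*\vt$. By \eqref{weak} and the moment conditions on $G_0$, every derivative of $\Phi-\Psi$ is negligible. Since $|\na^nG_0|\lesssim|x|^{-1-n}$ uniformly in $\ka$, the derivatives of $G_0*\varpi_B$ decay like $r^{-N-2}$. The charges $\Gamma_j$ contribute only $O(\ka b)$. Hence
\begin{equation}\label{phi}
\|\na\varphi_i'\|_{C^n(x_i+B_{1/4})}\le C_{k,n}b_i\qquad\text{for all }n\ge0 .
\end{equation}
This bound uses only $\|e_j\|\le b_j$, so $C_{k,n}$ does not depend on $C_*$ or $\rho$. We fix $C_*$ larger than $C_{k,0}$ and than the coefficients of $(\Gamma_i+s_i+\Pi_i)/b_i$. Then $s'$ and $\varphi'$ lie in the required sets.

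\medskip
\noindent\texttt{Step 4: forces.} Let $Y=\sum Y_i$ be a vector distribution, with $Y_i$ supported in $x_i+B_{1/4}$. We associate with it a load $\mathcal LY$. For each $i$, place the force $\int Y_i$ at $x_i$. Then add a couple, on $x_i$ and a fixed neighbor in the same block, with torque $\int(x-x_i)^\perp\cdot Y_i$. The map $\mathcal L$ is linear and preserves total force and torque.

Expand $\mathcal L\sum_i\tilde\Theta_i\na\varphi_i'$. The $\mu$--$\mu$ interactions through $G_0$ along bonds give the tensions $T_{ij}$. Group the other interactions through $G_0$ by unordered pairs of blocks $B,B'$, allowing $B=B'$. Only $r\le2\ka$ occurs, and by \eqref{newton} each of the following groups is balanced.
\begin{itemize}
\item The $\mu$--$\mu$ interactions of unbonded sites have size at most $\bigl(C(1.7/1.9)^{4k}+C_k\ka^{-1}\bigr)r^{-6}b_B^2$. Use \eqref{tension} where $G_0=G$, and the bound $C_kr^{-4k}b_B^2$ where $r\gtrsim\ka$.
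\item The $e$--$e$ and $e$--$\mu$ interactions have size at most $C_k\rho\,r^{-N-2}b_B^2$, by the moment conditions.
\item The interactions involving some $\Gamma_i$ have size at most $C_k\ka^{-10}b_B^2$.
\end{itemize}

It remains to treat the terms containing $\Phi$, which we replace by $\Psi$ at negligible cost. In $\varpi_B\na\Psi$, replace $\Psi$ by its Taylor polynomial of degree $N$ at $x_B$, again at negligible cost. The result is balanced because $\varpi_B$ annihilates $\cP_N$. Its size is at most $C_k\ka^{-10}b_B^2$. The last term is
\[
\sum_BL^2(\vt\na\Psi)(x_B)\delta_{x_B}\approx\sum_BL^2(\dv\sigma)(x_B)\delta_{x_B}.
\]
Write $\sigma=\sum_{l=1}^3\sigma_l\,n_l\otimes n_l$. By Taylor's formula there are fixed linear combinations $\tilde\sigma_l$ of $(n_l\cdot\na)^j\sigma_l$, $0\le j\le N$, such that $L^2n_l\cdot\na\sigma_l(x)\approx\tilde\sigma_l(x+Ln_l)-\tilde\sigma_l(x)$. Up to a negligible load, the last term is therefore
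\[
\sum_{B,l}\tilde\sigma_l(x_B)\,n_l\,(\delta_{x_B-Ln_l}-\delta_{x_B}).
\]
Each summand is balanced, lies on kept blocks, and has size $O(\ka^{-18}b_B^2)$.

Now \eqref{resolve} gives
\begin{equation}\label{loads}
\mathcal L\sum_i\tilde\Theta_i\na\varphi_i'=\bigl(\text{tensions }T_{ij}+t_{ij}\text{ in the bonds}\bigr)+\mathfrak r,\qquad|t_{ij}|\le\varepsilon b_i^2,
\end{equation}
where $\mathfrak r$ is a negligible load and $\varepsilon=C(1.7/1.9)^{4k}+C_k\rho+C_k\ka^{-1}$. All terms depend continuously on the unknowns. For a bond $i\to j$ set
\begin{equation}\label{update}
y_{ij}'=-b_i^{-1}\bigl(E_{ij}+r_{ij}^2(r_{ij}/r_*)^{4k}t_{ij}\bigr).
\end{equation}
Since $r_{ij}<r_*$, we have $|y_{ij}'|\le C(k^{-1}+\varepsilon)b_j$. This is at most $b_j$ when $k,\rho,\ka$ are chosen in the stated order.

\medskip
\noindent\texttt{Step 5: conclusion.} Schauder's theorem gives a fixed point in $\mathcal K$. There $\tilde\Theta_i=\Theta_i$ and $\varphi_i=\varphi_i'$. By \eqref{phi} and Lemma \ref{vortex}(ii), $\theta^\sharp:=\sum\Theta_i=O_1(\ka^{10}b)$.

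By \eqref{tension} and \eqref{update}, $T_{ij}+t_{ij}=0$ on each bond. By Lemma \ref{vortex}(ii), the couples in $\mathcal L\sum\Theta_i\na\varphi_i$ vanish. So \eqref{loads} says that the forces $\int\Theta_i\na\varphi_i$ are the entries of $\mathfrak r$. On $x_i+B_\rho$ we have $\psi+\La^{-1}\theta^\sharp=G*\Theta_i+\varphi_i+\text{const}$. Lemma \ref{vortex}(ii) now gives the first relation in \eqref{lat}.

The second relation holds with $v^\sharp=G_0*\na^\perp\theta^\sharp$, because $\na\Phi\approx\na\Psi$. As $\|G_0\|_1\lesssim\ka$, we have $v^\sharp=O_1(\ka^{11}b)$. The third relation follows from \eqref{weak}. All supports lie within $C\ka\le\ka^2$ of $\supp\vt\cup\supp\sigma$. Returning to the original unit of length completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $\vt$ be a mean-zero trigonometric polynomial, and let $\psi=0$. The field $g=\vt\na\La^{-1}\vt$ has zero mean. Hence $g=\dv\sigma$ with $\sigma=\na v+(\na v)^{\intercal}-(\dv v)I$ and $v=\Delta^{-1}g$. The hypotheses of Proposition \ref{lattice} hold with $b=h^{-1/2}$ and $\ka\sim h^{-\eta}$. We choose $10\eta<\min(1,s-\frac12)$ and repeat its proof, keeping all blocks.

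The load $\mathfrak r$ in \eqref{loads} now has zero total force, because $G_0$ and $G_1$ are even and $\psi=0$. Lift $\mathfrak r$ to a fundamental domain in $\R^2$. Cancel its torque by placing opposite forces at two different lifts of one site. This does not change its projection to the torus. The lifted load is balanced, so it is a sum of tensions, obtained along chains of blocks as in Step 1. The cost is a fixed power of $1/d$, so these tensions are negligible. Project them to the torus and include them in $t_{ij}$.

Then \eqref{loads} holds with $\mathfrak r=0$, and the fixed point satisfies $u[\theta^\sharp]\cdot\na\theta^\sharp=0$ exactly. Subtracting the mean preserves this equation. Finally, by \eqref{lat},
\[
\|\theta^\sharp-\vt\|_{\dot H^{-s}}\lesssim h^s\ka^{10}h^{-1/2}+\text{negligible}\longrightarrow0\qquad\text{as }h\to0 .\qedhere
\]
\end{proof}

\section{Some technical lemmas}\label{appB}

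We first construct a nondegenerate radial vortex with many vanishing moments. Polar coordinates are denoted by $(r,\phi)$.

\begin{lemm}\label{radial}
For each $J$ there are disjoint closed annuli $\cN_1,\dots,\cN_{J+2}\subset B_{1/2}$ centered at $0$, smooth nonincreasing functions $H_j(r)$ that pass from $1$ to $0$ within the interior of $\cN_j$, and numbers $c_j\ne0$ with the following properties. Put $\theta_c=\sum c_jH_j$, $\psi_c=G*\theta_c$ and $\cN=\bigcup\cN_j$.
\begin{enumerate}
\item[(i)] The moments $\int\theta_c|x|^{2k}$, $0\le k\le J$, vanish. As linear functions of $c$ they are independent.
\item[(ii)] $\psi_c'\ne0$ on $\cN$.
\item[(iii)] On continuous functions on $\cN$ with zero circular means, the kernel of $\mathcal A\xi=\psi_c'\xi-G*(\theta_c'\xi)$ is spanned by $\cos\phi$ and $\sin\phi$.
\end{enumerate}
\end{lemm}

\begin{proof}
The inclusion in $B_{1/2}$ is arranged at the end by dilation. We have $G*(g(r)e^{in\phi})=e^{in\phi}K_ng$, where $K_ng(r)=\int K_n(r,s)g(s)\,ds$ and
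\[
K_n(r,s)=\frac s{2\pi}\int_0^{2\pi}\frac{\cos n\phi\,d\phi}{|r-se^{i\phi}|}
=\frac s{\max(r,s)}\sum_{k\ge0}\alpha_k\alpha_{k+n}\Bigl(\frac{\min(r,s)}{\max(r,s)}\Bigr)^{2k+n},\qquad\alpha_k=4^{-k}\binom{2k}k .
\]
Thus $K_1\ge K_2\ge\dots>0$, and $rK_n(r,s)$ is symmetric. Near a point of the diagonal, $K_n=\frac1\pi\log\frac1{|r-s|}+O_n(1)$. The difference $K_1-K_n$ is continuous, with diagonal value
\[
\omega_n=\frac1{2\pi}\int_0^{2\pi}\frac{\cos\phi-\cos n\phi}{2\sin(\phi/2)}\,d\phi=\frac1\pi\sum_{i=1}^{n-1}\frac2{2i+1}.
\]
Differentiating $\psi_c=G*\theta_c$ in $x_1$ gives $\psi_c'=K_1\theta_c'$.

\smallskip
\noindent\texttt{Sharp steps.} Let $r_j^2=z_j=t^{-j}$ with $t$ small, and let $c_jz_j=\prod_{i\ne j}(z_j-z_i)^{-1}$. Put $w_{j,k}=c_jz_j^{k+1}$. Lagrange interpolation gives $\sum_jw_{j,k}=0$ for $0\le k\le J$. With Vandermonde's determinant, this is (i) for $H_j=\mathbf 1_{\{r<r_j\}}$. Also
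\[
|c_{j+1}/c_j|\sim t^j,\qquad|w_{j+1,k}/w_{j,k}|\sim t^{j-1-k}\quad\text{uniformly in }k .
\]
Let $\Omega_j=c_j^{-1}\sum_{i\ne j}c_iK_1(r_j,r_i)$. The terms with $i>j$ tend to $0$ with $t$. The others add up to $\sum_k\alpha_k\alpha_{k+1}\sum_{i<j}w_{i,k}/w_{j,k}$. For $k\le j-2$, the inner sum is $-1+O(t)$ by the moment identity. For $k\ge j-1$ it is $O(t^{k-j+2})$. Therefore
\[
\Omega_j\longrightarrow-\sum_{0\le k\le j-2}\alpha_k\alpha_{k+1}\qquad\text{as }t\to0 .
\]
This limit is rational, and it vanishes only for $j=1$. On the other hand $\omega_1=0$, $\omega_n$ is irrational for $n\ge2$, and $\omega_n\to\infty$. So for small $t$, the numbers $|\omega_n+\Omega_j|$ with $(n,j)\ne(1,1)$ have a positive lower bound independent of $t$. Since $K_n(r_j,r_i)\le K_1(r_j,r_i)\to0$ for $i\ne j$, we can fix $t$ so that the system
\begin{equation}\label{matrix}
(\omega_n+\Omega_j)\zeta_j=\sum_{i\ne j}K_n(r_j,r_i)\zeta_i,\qquad1\le j\le J+2,
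\end{equation}
has only the zero solution if $n\ge2$, or if $n=1$ and $\zeta_1=0$.

\smallskip
\noindent\texttt{Smooth steps.} Let $-H_j'=\beta_j=\varepsilon^{-1}\beta_0((r-r_j)/\varepsilon)$, where $\beta_0\ge0$ is a smooth bump of mass one. Adjust $c$ by $o(1)$ as $\varepsilon\to0$ so that (i) holds. On $\supp\beta_j$ we have $K_1\beta_j=\frac1\pi\log\frac1\varepsilon+O(1)$. So (ii) holds for small $\varepsilon$, on annuli slightly larger than these supports.

By (ii), an element of $\ker\mathcal A$ is determined by its values on the supports. If $\xi(r)e^{in\phi}\in\ker\mathcal A$ and $\zeta=c_j\xi$ on $\supp\beta_j$, then on that set
\begin{equation}\label{mode}
\zeta\,\bigl(K_1\beta_j+\Omega_j+o(1)\bigr)=K_n(\beta_j\zeta)+\sum_{i\ne j}K_n(\beta_i\zeta).
\end{equation}
For $n=1$, $\xi=1$ is a solution. Suppose that (iii) fails along a sequence $\varepsilon\to0$. Then there are real solutions with $\max|\zeta|=1$ and either $n\ge2$, or $n=1$ and $\int\beta_1\zeta=0$.

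At a point where $|\zeta|=1$, \eqref{mode} gives $(K_1-K_n)\beta_j\le C$ with $C$ independent of $n$. By monotonicity in $n$, and since $\omega_n\to\infty$, the mode $n$ stays bounded. We may assume it is constant. Put $\zeta_j=\int\beta_j\zeta$. The logarithmic terms in \eqref{mode} give $|\zeta-\zeta_j|\log\frac1\varepsilon\le C$ on $\supp\beta_j$. Now integrate \eqref{mode} against $r\beta_j(r)\,dr$, and use $\int r\beta_j\zeta K_1\beta_j=\int r\beta_jK_1(\beta_j\zeta)$. Along a subsequence, $(\zeta_j)$ converges to a nonzero solution of \eqref{matrix} of the excluded kind. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{vortex}]
We first work at unit scale. Let $c^0$ be the coefficients from Lemma \ref{radial}, and let $c$ be near $c^0$. The operator $\mathcal A$ is an invertible multiplication plus a compact operator on $C(\cN)$, and it commutes with rotations. It is therefore Fredholm of index zero, both on radial functions and on functions with zero circular means. Choose a finite-dimensional space $E$ of polynomials in $r$ that complements its range on radial functions.

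For small $\xi\in C(\cN)$, let $\Theta=\theta_c(r+\xi)$ on $\cN$ and $\Theta=\theta_c$ elsewhere. Define $H_1(r+\xi)$ on $\R^2$ in the same way. Given a small $\varphi\in C(\overline B_1)$, we solve for $(\xi,q,U)\in C(\cN)\times E\times\R^2$ the equations
\begin{equation}\label{ift}
(\psi_c+q)(r+\xi)=G*\Theta+\varphi+\mathbf 1_{\cN_1}U\cdot x\quad\text{on }\cN,\qquad\int xH_1(r+\xi)\,dx=0 .
\end{equation}
For $\varphi=0$, the triple $(0,0,0)$ is a solution for every $c$. The equations are $C^1$ in all variables. At $c=c^0$ their linearization is
\[
(\xi,q,U)\mapsto\Bigl(\mathcal A\xi+q-\mathbf 1_{\cN_1}U\cdot x,\ \int xH_1'\xi\,dx\Bigr).
\]
On functions with zero circular means, the range of $\mathcal A$ has codimension two and is annihilated by $\partial_1\theta_c$ and $\partial_2\theta_c$. Since $\int_{\cN_1}(U\cdot x)\na\theta_c=-c_1U\int H_1$, the first component is onto. The second component maps the span of $\cos\phi$ and $\sin\phi$, which lies in $\ker\mathcal A$, onto $\R^2$. So the linearization is onto and has a finite-dimensional kernel. The implicit function theorem, applied on a complement of that kernel, gives a solution that is $C^1$ in $(c,\varphi)$ and vanishes for $\varphi=0$. In particular
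\begin{equation}\label{deform}
\|\Theta-\theta_c\|_\infty\lesssim\|\varphi\|_\infty .
\end{equation}

The function $\psi_c+q$ has a smooth inverse on each annulus. Convolution with $G$ maps compactly supported bounded functions to $C^{1/2}$, and it gains one derivative in H\"older spaces. So if $\varphi$ is smooth, \eqref{ift} shows inductively that $\xi$ and $\Theta$ are smooth, with the stated bounds. On each annulus, the right side of the first equation in \eqref{ift} and $\Theta$ are both functions of $r+\xi$. Hence
\[
\na^\perp(G*\Theta+\varphi)\cdot\na\Theta=V\cdot\na\Theta^*,\qquad\Theta^*=\frac{H_1(r+\xi)}{\int H_1(r+\xi)\,dx},
\]
with a constant vector $V$. Test this identity with $x$ and with $|x|^2$, using \eqref{newton} and $\int x\Theta^*=0$. We get $V=\int\Theta\na^\perp\varphi$ and $\int\Theta\,x^\perp\cdot\na\varphi=0$.

Now let $\Pi=\sum\pi_jt^j$ and $\varphi$ be as in the lemma. By Lemma \ref{radial}(i), choose $c=c^0+O(\rho)$, affine in $\Pi$, with
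\[
\int\theta_c|x|^{2j}dx=4^j(j!)^2\pi_j\,\rho^{2J+1-2j},\qquad0\le j\le J .
\]
Let $\Theta^1$ be the above solution for the potential $\rho^{2J+2}\varphi(\rho\,\cdot)=O(\rho^{2J+3})$, and put $\Theta=\rho^{-2J-3}\Theta^1(\cdot/\rho)$. Then (ii) follows by scaling. By \eqref{deform}, $\Theta$ differs from $\rho^{-2J-3}\theta_c(\cdot/\rho)$ by $O(\rho^2)$ in $L^1$. The mean of $g$ over the circle of radius $r$ is
\[
\sum_{j\le J}\frac{r^{2j}}{4^j(j!)^2}\Delta^jg(0)+O\bigl(r^{2J+2}\|g\|_{C^{2J+2}}\bigr).
\]
Integrating against $\rho^{-2J-3}\theta_c(\cdot/\rho)$ gives (i).
\end{proof}

\begin{lemm}\label{beam}
Let $g=O_h(1)$ be a balanced vector field supported in $[-th,th]\times[-ch,ch]$, where $t\ge1$ and $1\le c\le11$. Then $g=\dv\sigma$ for a tensor $\sigma=O_h(t^2h)$ supported in the same rectangle. If $g$ is even, $\sigma$ can be taken odd. If, for some $t'\ge1$,
\[
\int g_2\,dx_2=\int x_2g_1\,dx_2=0\ \text{ for all }x_1,\qquad\int\Bigl|\int g_1\,dx_2\Bigr|\,dx_1\lesssim t'h^2,
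\]
then $\sigma=O_h(t'h)$.
\end{lemm}

\begin{proof}
By scaling let $h=1$. Fix an even $\zeta\in C_c^\infty(-1,1)$ of mass one, and let $\partial_i^{-1}$ denote integration from $-\infty$. Put
\[
p=\partial_1^{-1}\int g_1\,dx_2,\qquad q=\partial_1^{-1}\Bigl(\int x_2g_1\,dx_2+\partial_1^{-1}\int g_2\,dx_2\Bigr).
\]
Both are supported in $[-t,t]$, because $g$ is balanced. Define
\[
\sigma_{11}=p(x_1)\zeta(x_2)-q(x_1)\zeta'(x_2),\qquad\sigma_{12}=\partial_2^{-1}(g_1-\partial_1\sigma_{11}),\qquad\sigma_{22}=\partial_2^{-1}(g_2-\partial_1\sigma_{12}).
\]
The choice of $p$ makes the integrand defining $\sigma_{12}$ have zero integral in $x_2$. Since $\int\sigma_{12}\,dx_2=q'-\int x_2g_1\,dx_2$, the choice of $q$ does the same for $\sigma_{22}$. So $\sigma$ is supported in the rectangle. In general $p,q=O_1(t^2)$. Under the additional hypotheses, $q=0$ and $p=O_1(t')$. If $g$ is even, take the odd part of $\sigma$.
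\end{proof}

\section{Bookkeeping of the error terms}\label{appC}

We verify the comparison used at the end of Proposition \ref{step}. Put $y=\la^{-1/96}a$ and $\delta=\min(1,y)^{40}$. By \eqref{par}, $\la^{25/m^2}\sim M^{25}$, and $(\la_+/\la)^{25/m^2}\le\ka$ because $m\ge1000$. Hence
\[
S\sim M^{-1}\delta\,ha^2,\qquad S_{m,\la_+}(A_+)\gtrsim\ka^{36}\,\mathcal W\,ha^2,\qquad\mathcal W:=M^{-25}\omega^2\min\bigl(1,\omega M^{-1/4}y\bigr)^{40}.
\]
The table lists, up to constants, the size of each error divided by $ha^2$ and a lower bound for $\mathcal W$ on the region where that error is not negligible.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{l|l|l|l}
\text{Error}&\text{Region}&\text{Size}/ha^2&\mathcal W\gtrsim\\ \hline
R_i^{\rm off}&\omega\ge1&M^{-37}\delta&M^{-35}\delta\\
R_i^{\rm node}&\omega\gtrsim M^2&\ka^2M^{-22}\delta&M^{-21}\delta\\
R_2^{\rm grid}&\omega\gtrsim M,\ y\lesssim M^{-3/4}&M^2y^{40}&M^7y^{40}\\
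R_M,\ R_T,\ R_D&\omega\gtrsim M,\ y\gtrsim M^{-3/4}&\ka^{14}M^{-23}&M^{-23}
\end{array}
\]
Negligible terms are at most $\la^{-10}$, while $S_{m,\la_+}(A_+)\ge\la_+^{-2}\ge\la^{-3}$. Every error is therefore $\lesssim\ka^{-1}S_{m,\la_+}(A_+)$.

\end{document}
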